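\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\n}{\mathfrak n}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{A classification of negatively curved cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fundamental groups of horospherical cusps in finite volume
manifolds of bounded negative curvature. They are the torsion-free extensions
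of nonpositively curved orbifold groups by nilpotent groups whose monodromy
comes from a totally geodesic map. Thus every infrasolvmanifold and every
circle bundle over a closed nonpositively curved manifold is a cusp
cross-section, while over a negatively curved base the semisimplified monodromy
must be finite or arithmetic. As a result, in each dimension $\ge 4$ there are
aspherical manifolds that collapse with bounded curvature and diameter but are
not the cross-section of any end.
\end{abstract}

\maketitle

\section{Introduction}

Consider a complete Riemannian manifold $V$ of finite volume with sectional
curvature $-1\le K<0$. By work of Gromov and Schroeder~\cite{Gr1,BGS} each end
of $V$ has a neighborhood $B\times[0,\infty)$, where $B$ is a closed manifold,
called a \emph{cross-section}. It is an old problem to decide which $B$ occur.
The simplicial volume, the Euler characteristic and the $\ell^2$-Betti numbers
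of $B$ vanish~\cite{Gr2,Be2}. If $\dim B\le4$, then $B$ is
aspherical~\cite{AP}, and non-aspherical cross-sections are restricted
in~\cite{BP}. If the universal cover of $V$ satisfies the visibility axiom,
then $B$ is an infranilmanifold~\cite{Ebe,JW,Qia}.

Many examples come from the following consequence of Ontaneda's
hyperbolization~\cite{Ont}, see~\cite[Theorem 1.1]{Be1}
and~\cite[Theorem 1.1]{FS}. The description of the metric on the ends is part
of his construction.

\begin{thm}[Ontaneda]\label{thm:ont}
Let $B$ be a closed connected manifold with $\mathrm{Wh}(\pi_1B)=0$. Suppose
that $\R\times B$ has a complete metric of bounded negative curvature that
gives $(-\infty,0]\times B$ finite volume and equals $dr^2+e^{2r}g_B$ for large
$r$. Then there is a complete finite volume manifold of $-1\le K<0$ with two
ends, each isometric up to scale to the negative end of $\R\times B$.
If $B$ bounds, there is one with a single such end.
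\end{thm}

Such metrics are known for infranilmanifolds~\cite{BK}, for $3$-dimensional
$Sol$ manifolds~\cite{Pha}, and for many graph manifolds~\cite{FS}.
Belegradek~\cite{Be1} found them for a class that is closed under products and
contains certain circle bundles over complex hyperbolic manifolds. He left open
the case of other circle bundles with non-torsion Euler class.

Apart from the graph manifolds, these ends are cusps in the classical sense.
Let $X$ be a Hadamard manifold of $-1\le K\le0$ with a Busemann function $b$.
Let $\pi$ be a discrete torsion-free isometry group of $X$ that preserves $b$
and is cocompact on its level sets. We call $\{b\le0\}/\pi$ a \emph{cusp} if
its volume is finite. In this paper we find all the fundamental groups of
cusps. The answer needs three definitions.

A \emph{weak Hadamard $Q$-manifold} is a simply connected manifold $Y$,
possibly a point, with a smooth proper cocompact action of a discrete group $Q$
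and an invariant $C^1$ metric. We require this metric to be a $C^1$ limit of
smooth invariant metrics of $-\kappa\le K\le\e_i$, where $\kappa$ is fixed and
$\e_i\to0$. Such $Y$ is a geodesically complete CAT($0$) space. The main
example is the universal cover of a closed orbifold of $K\le0$.

For a finite-dimensional real $Q$-module $E$ let $\cS(E)$ be the symmetric
space of inner products on $E$. We say that $E$ is \emph{geometric over $Y$} if
there is an equivariant totally geodesic map $Y\to\cS(E)$, that is, a $C^2$ map
with zero Hessian. Orthogonal modules are geometric, since constant maps are
allowed. If $Y$ is a symmetric space of noncompact type, so are the modules
that extend to its isometry group.

Finally, let $\Lambda$ be a finitely generated torsion-free nilpotent normal
subgroup of a group $\pi$. Then $\pi$ acts on the Lie algebra of the Mal'cev
completion of $\Lambda$. The composition factors of this real module are
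$\pi/\Lambda$-modules, which we call the \emph{monodromy factors}.

\begin{thm}\label{thm:main}
For a group $\pi$ the following are equivalent.
\begin{enumerate}
\item $\pi$ is the fundamental group of a cusp in a complete finite volume
manifold of $-1\le K<0$.
\item $\pi$ is the fundamental group of a cusp of $-1\le K\le0$.
\item $\pi$ is torsion-free and has a nontrivial finitely generated nilpotent
normal subgroup $\Lambda$ such that all monodromy factors are geometric over
some weak Hadamard $Q$-manifold $Y$, where $Q=\pi/\Lambda$.
\end{enumerate}
\end{thm}

The existence part holds for specific smooth manifolds. Let $\pi,\Lambda,Y$ be
as in (3), and let $N$ be the Mal'cev completion of $\Lambda$. Suppose that
$\pi$ acts smoothly on a principal $N$-bundle $\widetilde B\to Y$ so that the
action normalizes $N$, extends the action of $\Lambda\le N$, and covers the
action of $Q$. We call $B=\widetilde B/\pi$ a \emph{Seifert manifold} for
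$(\pi,\Lambda,Y)$. One always exists~\cite[Chapter 7]{LR}.

\begin{thm}\label{thm:real}
If $(\pi,\Lambda,Y)$ is as in Theorem~\ref{thm:main}\textup{(3)}, then every
Seifert manifold $B$ for it satisfies the assumptions of
Theorem~\ref{thm:ont}, with a metric whose negative end is, up to scale, a
cusp.
\end{thm}

\begin{cor}\label{cor:ex}
All infrasolvmanifolds, and all circle bundles and principal torus bundles over
closed manifolds of $K\le0$, are cross-sections of cusps in complete finite
volume manifolds of $-1\le K<0$. An amenable group is the fundamental group of
a cusp if and only if it is nontrivial, torsion-free and virtually polycyclic.
\end{cor}

Thus the way in which the fibers are twisted never matters. The monodromy, by
contrast, is rigid, although no symmetry of the cusp is assumed.

\begin{cor}\label{cor:hyp}
Let $\pi$ be the fundamental group of a cusp. Let $\Lambda'$ be a finitely
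generated nilpotent normal subgroup such that $Q'=\pi/\Lambda'$ is
non-elementary word hyperbolic, and let $\rho$ be the sum of its monodromy
factors. Then either $\rho(Q')$ is finite, or $Q'$ acts properly and
cocompactly on a rank one symmetric space, $\rho$ has finite kernel in $Q'$,
and $\rho(Q')$ has finite index in the group of integer points of its Zariski
closure.
\end{cor}

The next result, which is close to arguments in~\cite{BP,AP}, shows that being
a cusp is often forced by the topology.

\begin{thm}\label{thm:end}
Let $V$ be complete with $-1\le K<0$, and let $B\times[0,\infty)$ be a finite
volume neighborhood of an end, with $B$ closed and connected. Suppose that the
image $\Gamma$ of $\pi_1B\to\pi_1V$ has a nontrivial abelian normal subgroup
$A$. Then $B$ is aspherical and $\pi_1$-injective. If moreover the image of
$\Gamma$ in $\mathrm{Aut}(A)$ has finite abelianization, then the end is a
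cusp.
\end{thm}

\begin{cor}\label{cor:obs}
Let $B$ be a flat $T^2$-bundle over a closed orientable surface whose monodromy
is onto $SL_2(\Z)$, and let $k\ge0$. Then no end of a complete finite volume
manifold of $-1\le K<0$ has cross-section with fundamental group
$\pi_1(B\times T^k)$.
\end{cor}

These manifolds are aspherical and collapse with bounded curvature and
diameter, so none of the obstructions listed above applies to them.

To prove Theorem~\ref{thm:real} we shrink the fibers along a central series as
in~\cite{BK}, and let the base decrease to a positive size as
in~\cite{Be1,Pha}. If the base converges at a polynomial rate, the negative
curvature so gained beats the exponentially small effect of the twisting. For
the converse we pass to a limit down the cusp, in the spirit of the work of
Fukaya and Yamaguchi on almost nonpositive curvature~\cite{FY}. In the limit,
each geodesic of the base spans a flat with the direction of the cusp. The main
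new observation is that the Riccati inequality, used in \emph{all} directions
of these flats, makes the volume of the fibers log-convex. Since the monodromy
is unimodular, equality must hold, and this forces the monodromy to be
geometric.

We do not classify the ends that are not cusps, such as those
in~\cite{AS,FS}. We also do not know whether the metric on $Y$ in
Theorem~\ref{thm:main} can always be taken smooth, or whether the assumption on
the abelianization in Theorem~\ref{thm:end} is needed.

\section{Curvature formulas}\label{sec:curv}

Write $k(\xi,\xi')=\langle R(\xi,\xi')\xi',\xi\rangle$. Let $(M,g_M)$ be a
Riemannian manifold, and let $G\colon M\to\cS(E)$ be smooth. For $Z\in TM$ set
$S_Z=\frac12G^{-1}\partial_ZG$, which is self-adjoint with respect to $G$. We
normalize the metric of $\cS(E)$ so that it pulls back to $\tr(S_ZS_{Z'})$.
Then its geodesics are the curves $G_0e^{2tS}$, its curvature pulls back to
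$-|[S_Z,S_{Z'}]|^2$, and the Hessian of $G$ is the symmetric tensor
\[
D(Z,Z')=\partial_ZS_{Z'}-S_{\nabla_ZZ'}+[S_Z,S_{Z'}].
\]

Give $M\times E$ the metric $g_M+G$. Let $e_a$ be an orthonormal frame on $M$,
and set $S_a=S_{e_a}$. For constant vector fields $U,U'$ on $E$ we have
$\nabla_ZU=\nabla_UZ=S_ZU$ and
$\nabla_UU'=-\sum\langle S_aU,U'\rangle e_a$, whence
\[
R(Z,Z')U=-[S_Z,S_{Z'}]U,\qquad R(U,Z)Z'=-\big(D(Z,Z')+S_{Z'}S_Z\big)U.
\]
The components of $R$ with an odd number of entries in $E$ vanish, because
$-\mathrm{id}_E$ is an isometry, and those with all entries in $E$ are given by
the Gauss equation. For $\xi=Z+U$ and $\xi'=Z'+U'$ set
\[
\alpha=Z\wedge Z',\qquad
\beta=Z\otimes U'-Z'\otimes U=\sum e_a\otimes\beta_a,\qquad
\gamma=U\wedge U'.
\]
Then $|\xi\wedge\xi'|^2=|\alpha|^2+|\beta|^2+|\gamma|^2$, and
\begin{multline}\label{eq:curv}
k(\xi,\xi')=k_M(Z,Z')-\Big|\sum_a S_a\beta_a\Big|^2
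-\sum_{a,b}\langle D(e_a,e_b)\beta_a,\beta_b\rangle\\
+2\langle[S_Z,S_{Z'}]U,U'\rangle
-\sum_a\langle S_aU\wedge S_aU',\gamma\rangle .
\end{multline}

\begin{lem}\label{lem:model}
Let $(Y,\bar g)$ be a Riemannian manifold, and let $G=\bigoplus G_j$ with
$G_j\colon Y\to\cS(E_j)$ smooth. Suppose that $\sum|S_a|^2\le\sigma^2$,
$|D|\le\e$ and
\begin{equation}\label{eq:base}
k_{\bar g}(Z,Z')\le-|[S_Z,S_{Z'}]|^2+\e|Z\wedge Z'|^2 .
\end{equation}
Let $h(r)\ge 10(1+\sigma)$ be such that $\mu=h'/h$ is nondecreasing with values
in $(0,1]$. Let $\lambda_j(r)$ satisfy $\lambda_j'\ge1$ and
$|\lambda_j''|\le\mu/4$. Then the metric
\[
dr^2+h^2\bar g+\sum e^{2\lambda_j}G_j
\]
on $\R\times Y\times\bigoplus E_j$ has $K\le-\mu^2/4+C\e$, where $C$ depends
only on the dimension.
\end{lem}

\begin{proof}
Apply \eqref{eq:curv} with $g_M=dr^2+h^2\bar g$ and $e_0=\partial_r$. The
operator $T=S_0=\bigoplus\lambda_j'$ satisfies $T\ge1$ and commutes with all
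$S_Z$. In the new metric $\sum_{a>0}|S_a|^2\le10^{-2}$. We omit terms of size
$O(\e)$. For $Z,Z'$ tangent to $Y$ we then have
\[
D(\partial_r,\partial_r)=T',\qquad D(\partial_r,Z)=-\mu S_Z,\qquad
D(Z,Z')=\mu\langle Z,Z'\rangle T.
\]
Set $u=\sum_{a>0}S_a\beta_a$ and $p^2=\sum_{a>0}|\beta_a|^2$, so that
$|u|\le p/10$. The second and third terms of \eqref{eq:curv} add up to at most
\[
-|T\beta_0+u|^2+\tfrac\mu4|\beta_0|^2+2\mu|u||\beta_0|-\mu p^2 .
\]
Since $|T\beta_0+u|^2\ge\mu\big(\frac34|\beta_0|^2-3|u|^2\big)$, this is at
most $-\frac\mu4|\beta|^2$.

As $h''/h\ge\mu^2$, the curvature formula for warped products and
\eqref{eq:base} bound the first term by $-\mu^2|\alpha|^2-h^2|[S_Z,S_{Z'}]|^2$.
The commutator is skew, so the fourth term is at most
$h^2|[S_Z,S_{Z'}]|^2+h^{-2}|\gamma|^2$. The last term is at most
$-(1-10^{-2})|\gamma|^2$. Adding these estimates proves the lemma.
\end{proof}

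\section{Seifert manifolds}\label{sec:seif}

In this section we prove Theorem~\ref{thm:real}. The group $Q$ is CAT($0$), and
the preimages in $\pi$ of its virtually cyclic subgroups are virtually
polycyclic. By~\cite{Weg,BFL} and the inheritance property for extensions,
$\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture, so
$\mathrm{Wh}(\pi)=0$.

Choose a composition series $\n=\n_1\supset\dots\supset\n_{l+1}=0$ for the
$\pi$-action on the Lie algebra of $N$, and set $E_j=\n_j/\n_{j+1}$. The group
$\Lambda$ acts trivially on $E_j$, and hence so does $N$. Let
$G_j\colon Y\to\cS(E_j)$ be equivariant and totally geodesic.

\smallskip\emph{Smoothing.}
Approximate $G=\bigoplus G_j$ in $C^2$ by smooth equivariant maps
$G^i=\bigoplus G^i_j$. Give $Y$ its $i$-th smooth approximating metric, and let
$\bar g_i$ be the metric induced on the graph of $G^i$ in
$Y\times\prod\cS(E_j)$. The metrics $\bar g_i$ converge in $C^1$, and the
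second fundamental forms of the graphs tend to zero. By the Gauss equation the
curvatures of $\bar g_i$ are uniformly bounded, and $(\bar g_i,G^i)$ satisfies
the assumptions of Lemma~\ref{lem:model} with a fixed $\sigma$ and with
$\e_i\to0$. Given a small $\delta>0$, pass to a subsequence, indexed by
$i\ge0$, such that both $\e_i$ and the $C^1$ distance from $(\bar g_i,G^i)$ to
the limit are less than $\delta e^{-i}$.

\smallskip\emph{Frames.}
Let $\cV^j\subset T\widetilde B$ be spanned by the fields generated by $\n_j$.
The group $N\pi$ acts properly, so there is an $N\pi$-invariant splitting
$T\widetilde B=\cV_0\oplus\cV_1\oplus\dots\oplus\cV_l$ with
$\cV^j=\cV_j\oplus\cV^{j+1}$ for $j\ge1$. We identify $\cV_0$ with the pullback
of $TY$, and $\cV_j$ with $\widetilde B\times E_j$ for $j\ge 1$.

Let $Z_a$ be the lifts to $\cV_0$ of coordinate fields on $Y$, and let $U_j$
stand for any of the sections of $\cV_j$ given by a fixed basis of $E_j$. All
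these fields are $N$-invariant. An $N$-invariant field commutes with the fields
generated by $\n$, and $U_j$ differs from one of the latter by a section of
$\cV^{j+1}$. Therefore
\begin{equation}\label{eq:brackets}
[Z_a,Z_b]\in\cV^1,\qquad [Z_a,U_j]\in\cV^{j+1},\qquad
[U_j,U_m]\in\cV^{\max(j,m)+1},
\end{equation}
and the coefficients of these brackets are functions on $Y$. By cocompactness
it suffices to work over finitely many relatively compact charts.

\smallskip\emph{The metrics.}
Let $\mu>0$ be smooth and nondecreasing, with $\mu=r^{-2}$ for $r\le-2$ and
$\mu=1$ for $r\ge0$. Set $h=10(1+\sigma)\exp\int_{-\infty}^r\mu$. Choose
$\kappa_j$ with $\kappa_j=3^jr$ for $r\le0$, with $\kappa_j'\ge1$ and
$|\kappa_j''|\le\frac14$ everywhere, and with $\kappa_j'=1$ for large $r$. For
a large constant $L$ set $\lambda_j=\kappa_j-3^jL$. The formula
\[
\mathbf g_i=dr^2+h^2\bar g_i+\sum e^{2\lambda_j}G^i_j
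\]
defines a $\pi$-invariant metric on $\R\times\widetilde B$.

We compare $\mathbf g_i$ with the metric of Lemma~\ref{lem:model}, using for
both the frame $\partial_r$, $h^{-1}Z_a$, $e^{-\lambda_j}U_j$. The Gram
matrices coincide and depend only on the point of $Y$. By \eqref{eq:brackets}
the structure functions differ by smooth functions on $Y$ times
\[
h^{-2}e^{\lambda_p},\qquad h^{-1}e^{\lambda_p-\lambda_j}\ \ (p>j),\qquad
e^{\lambda_p-\lambda_j-\lambda_m}\ \ (p>j,m).
\]
Since $3^p>3^j+3^m$, these differences and their first derivatives along the
frame are at most $Ce^{-L}\min(1,e^r)$. Here and below $C$ is independent of
$i$, $\delta$ and $L$.

In any frame the components of the $(0,4)$ curvature tensor are sums of two
terms. The first is a linear combination, with constant coefficients, of second
derivatives of the Gram matrix. The second is a polynomial in the Gram matrix,
the structure functions, their first derivatives, and the inverse of the Gram
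matrix. Hence the curvatures of the $\mathbf g_i$ are uniformly bounded, and
\[
K_{\mathbf g_i}\le-\mu^2/4+C\delta e^{-i}+Ce^{-L}\min(1,e^r).
\]

Take a partition of unity $\chi_i(r)$ with uniformly bounded first and second
derivatives, where $\chi_0$ is supported in $r>-1$, and $\chi_i$ in $|r+i|<1$
for $i\ge1$. Set $\mathbf g=\sum\chi_i\mathbf g_i$. Near $r=-i$ the Gram
matrices being combined differ by $O(\delta e^{-i})$ in $C^1$. By the same
description of the curvature tensor, the tensor of $\mathbf g$ differs from
$\sum\chi_iR_{\mathbf g_i}$ by $O(\delta e^{-i})$. Thus $K_{\mathbf g}$ is
bounded, and
\[
K_{\mathbf g}\le-\mu^2/4+C(\delta+e^{-L})\min(1,e^r),
\]
which is negative if $\delta$ is small and $L$ is large.

The metric $\mathbf g=dr^2+g_r$ descends to a complete metric on $\R\times B$,
and $g_r=e^{2r}g_B$ for large $r$. The set $\{r\le0\}$ has finite volume,
because there $h$ is bounded and $e^{\lambda_j}$ decays exponentially. Finally,
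$\partial_rg_r\ge\big(2\mu-C\delta\min(1,e^r)\big)g_r>0$. So $r$ is a convex
function with unit gradient on $\R\times\widetilde B$, and hence is a Busemann
function. This proves Theorem~\ref{thm:real}.\qed

\section{Limits of cusps}\label{sec:lim}

In this section and the next, $\{b\le0\}/\pi$ is a cusp as in the introduction,
and $n=\dim X$. Let $\phi_t$ be the flow of $-\nabla b$. Fix $x_0$ with
$b(x_0)=0$, and set $x_t=\phi_tx_0$. For $t\ge0$ the map $\phi_t$ is
$1$-Lipschitz and commutes with $\pi$. Therefore the displacement at $x_t$ of
each element of $\pi$ is nonincreasing in $t$, and the intrinsic diameters of
$\{b=-t\}/\pi$ are at most some $d_0$.

The Ricci flow on $X/\pi$ gives $\pi$-invariant metrics $g_\tau$ on $X$, for
$0<\tau\le\tau_0$, with $-C\le K\le C\tau$ and with all derivatives of
curvature bounded in terms of $\tau$. As $\tau\to0$ they converge uniformly in
$C^1$ to the metric $g$ of $X$, see~\cite{Shi,Kap}. By~\cite{Ham}, any sequence
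$t_i\to\infty$ has a subsequence along which
\[
(X,x_{t_i},g_\tau,g,b+t_i,\pi)\longrightarrow
(X_\infty,x_\infty,g_\tau,g,b,\cG).
\]
The convergence is smooth for $g_\tau$, is $C^1$ for $g$ and $b$, and is in the
equivariant Gromov--Hausdorff sense for the groups. We call the result a
\emph{limit}. Metric notions in $X_\infty$ refer to $g$, which is $C^1$ and
CAT($0$). The group $\cG$ is a closed group of isometries of each $g_\tau$, so
it is a Lie group acting smoothly and properly. It preserves $b$, and its
orbits are $d_0$-dense in the horospheres.

Let $N$ be the identity component of $\cG$, and view its Lie algebra $\n$ as a
space of Killing fields. Let $\ell(r)=\phi_{-r}x_\infty$. By a diagonal
argument, if we move the base point along $\ell$ and pass to a convergent
subsequence, we again get a limit. We may assume that each $\gamma\in\pi$
converges to some $\iota(\gamma)\in\cG$, and that the maps $\phi_{t_i}$
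converge to a map $j\colon X\to X_\infty$. Then $\iota$ is a homomorphism, and
$j$ is $\iota$-equivariant.

\begin{rmk}\label{rmk:reg}
Consider a $C^1$ metric that is a $C^1$ limit of smooth metrics of locally
uniformly bounded curvature. Its geodesics are determined by their initial
vectors, minimize up to a locally uniform length, and are $C^1$ limits of
geodesics of the smooth metrics. The quotient by a free proper action that
preserves all the metrics is of the same kind, because the O'Neill tensor
depends only on the $1$-jet of a metric.

For such a metric, a Lipschitz map $f$ to a smooth Riemannian manifold that
sends geodesics to constant speed geodesics is totally geodesic. Indeed, in
coordinates a geodesic deviates from its tangent line by $O(t^2)$. So the
symmetric second differences of $f$ are $O(t^2)$, and $f$ is $C^{1,1}$. Its
Hessian vanishes almost everywhere, and this equation shows that its second
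derivatives are continuous.
\end{rmk}

The next lemma adapts arguments of~\cite{FY}.

\begin{lem}\label{lem:nil}
The group $N$ is simply connected and nilpotent, it acts freely, and
$\cG=N\iota(\pi)$. There is a nontrivial finitely generated nilpotent normal
subgroup $\Lambda$ of $\pi$ that has finite index in $\iota^{-1}(N)$ and
converges to $N$.
\end{lem}

\begin{proof}
Let $q\colon\cG\to\cG/N$ be the projection. We claim that
\begin{equation}\label{eq:q}
\text{if $\gamma_i\in\pi$ converge to $\gamma\in\cG$, then
$q\iota(\gamma_i)=q(\gamma)$ for large $i$.}
\end{equation}
Let $O_i$ be the intrinsic ball of radius $R>d_0$ about $x_{t_i}$ in its
horosphere, and set $\Sigma_i=\{\theta\in\pi:\theta O_i\cap O_i\ne\emptyset\}$.
The curvature is bounded, so intrinsic distances in horospheres are bounded in
terms of extrinsic ones. Thus for large $R$ each $\Sigma_i$ contains $\gamma_i$
and a fixed finite generating set of $\pi$. Horospheres are simply connected,
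so $\pi$ has a presentation with generators $\Sigma_i$ and relators of length
three~\cite[I.8.10]{BH}. Hence for large $i$, sending an element of $\Sigma_i$
to the component of $\cG$ that it approximates defines a homomorphism
$\pi\to\cG/N$. It agrees with $q\iota$ on the fixed generators, and
\eqref{eq:q} follows. Consequently $q\iota$ is onto, and its kernel
$\Lambda^*$ converges to $N$.

Since $\cG$ acts properly and cocompactly on a simply connected horosphere,
$\cG/N$ is finitely presented. So $\Lambda^*$ is the normal closure of a finite
set. Let $\Lambda^*_i$ be generated by the elements of $\Lambda^*$ that move
$x_{t_i}$ by less than the Margulis constant. As $N$ is connected, for any $R$
and all large $i$ the group $\Lambda^*_i$ contains all elements of $\Lambda^*$
that move $x_{t_i}$ by at most $R$. Thus for large $i$ it contains the finite
set above, and is normalized by the generators of $\pi$. So
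$\Lambda^*=\Lambda^*_i$, which is finitely generated and virtually nilpotent by
the Margulis lemma.

The cusp has finite volume, so there are $\gamma_i\ne1$ whose displacements at
$x_{t_i}$ tend to zero. They subconverge to an element of the compact
stabilizer of $x_\infty$, and a power of this element lies in $N$. By
\eqref{eq:q}, $\Lambda^*$ is nontrivial. Let $\Lambda$ be its Fitting subgroup.
Any limit of $\Lambda$ is closed and of finite index in $N$, and so equals $N$.
In particular $N$ is nilpotent.

The maximal compact subgroup of $N$ is unique, and hence normal in $\cG$. Its
fixed point set is nonempty, convex, and invariant under $\cG$ and $\phi_t$, so
it is $d_0$-dense in $X_\infty$. A bounded convex function on $X_\infty$ is
constant, so the fixed point set is all of $X_\infty$. Thus $N$ has no
nontrivial compact subgroups, and the lemma follows.
\end{proof}

Hence $Q=\pi/\Lambda$ acts properly and cocompactly on the contractible
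manifold $Y=\{b=0\}/N$.

\begin{lem}\label{lem:factors}
The composition factors of $\n$, viewed as a $\pi$-module via $\Ad\circ\iota$,
are the monodromy factors of $\Lambda$. In particular $|\det\Ad|=1$ on $\cG$.
\end{lem}

\begin{proof}
Let $\Lambda=\Lambda_0\supset\dots\supset\Lambda_c=1$ be the upper central
series. We may assume that $\Lambda_k$ converges to a closed normal subgroup
$L_k$ of $\cG$. Let $\hat L_k\le N$ be the connected subgroup in which $L_k$ is
cocompact. Then $W_k=\hat L_k/\hat L_{k+1}$ is a vector group, say of dimension
$m_k$. Fix $k$, and choose $e_1,\dots,e_{m_k}\in L_k$ that project to a basis
of $W_k$. Use this basis to identify $W_k$ with $\R^{m_k}$. There is a compact
set $F\subset L_k$ such that $L_k=F\langle e_1,\dots,e_{m_k}\rangle L_{k+1}$.
Choose $a_{i,p}\in\Lambda_k$ converging to $e_p$.

Suppose that $s_i\in\Lambda_k$ converge to an element with image $s\in W_k$.
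We claim that
\begin{equation}\label{eq:lin}
s_i=\sum_p(s_p+o(1))\,a_{i,p}\quad\text{in }\
(\Lambda_k/\Lambda_{k+1})\otimes\R .
\end{equation}
Fix $R$ greater than the displacement of every element of $F$ at $x_\infty$.
Let $F_i$ be the finite set of elements of $\Lambda_k$ that move $x_{t_i}$ by
at most $R$. Let $\psi_i\colon F_i\to W_k$ be an approximation map to $L_k$
followed by the projection. By compactness, for large $i$ and each $f\in F_i$
there are $f'\in F_i$ and $\nu\in\Z^{m_k}$ with
\[
s_if\equiv f'\prod_p a_{i,p}^{\nu_p}\pmod{\Lambda_{k+1}},\qquad
\psi_i(f')+\nu=\psi_i(f)+s+o(1),
\]
uniformly in $f$. The map $f\mapsto f'$ has a periodic orbit, and averaging
these relations over it gives \eqref{eq:lin}.

Apply \eqref{eq:lin} to fixed generators of $\Lambda_k$. It shows that for
large $i$ the $a_{i,p}$ span $(\Lambda_k/\Lambda_{k+1})\otimes\R$, whose
dimension is therefore at most $m_k$. On the other hand,
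\[
n-1=\mathrm{cd}_{\mathbb Q}\,\pi\le\mathrm{rank}\,\Lambda+\dim Y
=\mathrm{rank}\,\Lambda+n-1-\sum m_k .
\]
So the $a_{i,p}$ form a basis. Now apply \eqref{eq:lin} to
$s_i=\gamma a_{i,p}\gamma^{-1}$, where $\gamma\in\pi$. It shows that the
matrices of $\gamma$ in these bases converge to the matrix of $\iota(\gamma)$
on $W_k$. The two modules thus have the same character, and hence the same
composition factors.
\end{proof}

Let $\n_0\subset\n$ consist of the fields that have constant length along
$\ell$. \emph{From now on we fix a limit for which $\dim\n_0$ is maximal.}

\begin{lem}\label{lem:split}
There are $C,c>0$ and a $\cG$-invariant ideal $\n_+$ such that
$\n=\n_0\oplus\n_+$, such that $|\nabla U|\le C|U|$ for $U\in\n$, and such that
$|U|(\phi_sx)\le Ce^{-cs}|U|(x)$ for $U\in\n_+$, $x\in X_\infty$ and $s\ge0$.
\end{lem}

\begin{proof}
Suppose that $|U_k|/|\nabla U_k|\to0$ at some points. Using $\cG$ we may assume
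that these points lie within distance $d_0$ of $\ell$. Recenter, normalize, and
pass to a limit. We get a nonzero element of the Lie algebra of the new limit
that vanishes at a point, contrary to Lemma~\ref{lem:nil}. This proves the
gradient bound.

The inner product that $\n$ acquires at $\ell(r)$ is nondecreasing in $r$. So
its derivative is positive semidefinite, and has $\n_0$ in its kernel. Hence
the orthogonal complement $\n_+$ of $\n_0$ is independent of $r$. We claim that
for some $k$ all $U\in\n_+$ and all $r$ satisfy
\[
|U|(\ell(r-2k))\le(1-1/k)\,|U|(\ell(r)).
\]
Otherwise choose counterexamples $U_k,r_k$, and recenter at $\ell(r_k-k)$. The
spaces $\n_0\oplus\R U_k$ then subconverge to a space of the same dimension,
whose fields have constant length along the new line. This contradicts
maximality.

So $\n_+$ decays exponentially along $\ell$. By the gradient bound, $\n_+$ is
the set of fields that tend to zero along one, or equivalently every, forward
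orbit of $\phi_t$. Thus it is $\cG$-invariant. The estimate at an arbitrary
point follows, since $\cG\ell$ is $d_0$-dense in each horosphere.
\end{proof}

Let $\cP=\R\times P$ be the union of the lines parallel to $\ell$, where the
first coordinate is $r=b$. It is closed and convex~\cite[II.2.14]{BH}. Its
stabilizer $N_0$ in $N$ has Lie algebra $\n_0$. The nontrivial elements of
$N_+=\exp\n_+$ have positive displacement that tends to zero along $\ell$, so
they do not lie in $N_0$. Hence $N=N_+\rtimes N_0$, and $N_0$ is connected.

\begin{lem}\label{lem:par}
The group $\cH=N_0\iota(\pi)$ preserves $\cP$ and is cocompact on $P$.
Geodesics of $\cP$ are orthogonal to $\n_+$, and the projection
$\cP\to X_\infty/N_+$ is an isometry.
\end{lem}

\begin{proof}
For $x\in X$ the distance $d(\phi_tx,x_t)$ converges as $t\to\infty$. So the
flow line through $j(x)$ is parallel to $\ell$. Thus $j(X)\subset\cP$, and
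$\iota(\pi)$ preserves $\cP$. Since $\pi$ is cocompact on horospheres, we have
$X_\infty=\cG j(X)=Nj(X)=N_+\cP$. Translates of $\cP$ that meet must coincide.
So $\cP\to X_\infty/N_+$ is bijective, and $P/N_0=Y$. The projection is
equivariant for the proper actions of $\cH$, which is cocompact on $P$. So it
is proper, and hence a homeomorphism.

A geodesic $c(t)$ in $P$ spans a flat strip $\R\times c$. A field $U\in\n_+$ is
orthogonal to $\partial_r$, and has constant inner product with the velocity of
any geodesic. So $\langle U,\partial_t\rangle$ is constant on every segment of
the strip that is not a flow line, and hence on the whole strip. It tends to
zero as $r\to-\infty$, so it vanishes. Thus geodesics of $\cP$ are horizontal,
and project to geodesics of the same length. By Remark~\ref{rmk:reg} the
projection is a local isometry, and therefore an isometry.
\end{proof}

It follows that $X_\infty/N=\R\times Y$ isometrically. By Remark~\ref{rmk:reg}
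the function $b$ is $C^2$ on $X_\infty/N_+$ and on $X_\infty/N$. So $P$ and $Y$
are geodesically complete $C^2$ manifolds with $C^1$ metrics.

\section{Monodromy}\label{sec:mon}

We keep the notation of Section~\ref{sec:lim}. The inner products of Killing
fields define an $\cH$-equivariant map $G\colon\cP\to\cS(\n_+)$. Along unit
speed geodesics of $\cP$ it is $C^{1,1}$, and almost everywhere
\begin{equation}\label{eq:cone}
\begin{gathered}
-CG\le G'\le CG,\qquad G''\le CG,\\
\tfrac12G''(U,U)\ge G'(U,W)-G(W,W)\quad\text{for all }U,W.
\end{gathered}
\end{equation}
To see this, note that Killing fields are Jacobi fields for each $g_\tau$. The
curvature bounds and Lemma~\ref{lem:split} therefore give, as $\tau\to0$,
\[
|\nabla_{\dot c}U|^2\le\tfrac12(|U|^2)''\le C|U|^2
\]
in the sense of distributions along any geodesic $c$. If $c$ lies in $\cP$ and
$U,W\in\n_+$, then by Lemma~\ref{lem:par}
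\[
\langle\nabla_{\dot c}U,W\rangle-\langle\nabla_{\dot c}W,U\rangle
=\langle[U,W],\dot c\rangle=0 .
\]
So $G'(U,W)=2\langle\nabla_{\dot c}U,W\rangle\le|\nabla_{\dot c}U|^2+|W|^2$,
and \eqref{eq:cone} follows. Lemma~\ref{lem:split} also gives
\begin{equation}\label{eq:decay}
G(r-s,p)\le C^2e^{-2cs}G(r,p)\quad\text{for }s\ge0.
\end{equation}
The point of writing the conditions in this form is that they are linear in
$G$. They also pass to subspaces. For positive definite $G$ and
$S=\frac12G^{-1}G'$ we have $\frac12G''=G(S'+2S^2)$. So taking $W=SU$ in
\eqref{eq:cone} gives the Riccati inequality $S'+S^2\ge0$.

\begin{lem}\label{lem:hom}
There is an $\cH$-invariant filtration of $\n_+$ with the following property.
For each of its successive quotients $E$ there are $a>0$ and an equivariant
map $G_E\colon P\to\cS(E)$ such that $e^{2ar}G_E$ satisfies \eqref{eq:cone}.
\end{lem}

\begin{proof}
Let $F\ne0$ be an invariant subspace of $\n_+$. Consider the convex cone of all
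equivariant maps from $\cP$ to the positive semidefinite forms on $F$ that
satisfy \eqref{eq:cone} and \eqref{eq:decay} with the given constants. It
contains $G|_F$. By the first condition in \eqref{eq:cone}, each of its
elements has constant null space, and those of trace $1$ at $x_\infty$ form a
compact convex set in the topology of locally uniform convergence.

Translations in $r$ preserve the cone. By the Schauder--Tychonoff theorem it
has a nonzero element $\tilde G$ with $\tilde G(r+1,p)=e^{2a}\tilde G(r,p)$,
and $a>0$ by \eqref{eq:decay}. The average
$\int_0^1e^{-2as}\tilde G(r+s,p)\,ds$ lies in the cone, and has the form
$e^{2ar}G_E(p)$. Its null space $F'\ne F$ is invariant, and it is positive
definite on $E=F/F'$. Start with $F=\n_+$, replace $F$ by $F'$, and repeat.
\end{proof}

Let $E$ be one of these quotients. Take a geodesic $c$ in $P$, and let
$S=\frac12G_E^{-1}G_E'$ along $c$. Apply the Riccati inequality for
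$e^{2ar}G_E$ to the geodesics $t\mapsto(-zt/a,c(t))$, with $z$ rational. We
find that for almost all $t$
\begin{equation}\label{eq:key}
S'+(S-z)^2\ge0\quad\text{for all }z\in\R .
\end{equation}
Taking $z$ to be an eigenvalue, we get $\langle S'u,u\rangle\ge0$ for every
eigenvector $u$ of $S$. Hence $\tr S'\ge0$, which means that
$v_E=\frac12\log\det G_E$ is convex on $P$. Here determinants are taken in a
fixed basis. An element of $\cH$ changes $v_E$ by a constant, namely minus the
logarithm of the absolute value of its determinant on $E$. In particular $v_E$
is $N_0$-invariant.

The next lemma is in the spirit of the results of~\cite{CM2} on unimodular
groups.

\begin{lem}\label{lem:stokes}
Let $u$ be a convex $N_0$-invariant function on $P$ that changes by additive
constants under $\cH$. Then $u$ is affine.
\end{lem}

\begin{proof}
Let $v_+$ be the sum of the functions $v_E$, and let $v_0$ be half the
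logarithm of the determinant of the metric on $\n_0$. Both descend to
$Y=P/N_0$, and $v_0+v_+$ is $Q$-invariant by Lemma~\ref{lem:factors}. The
volume density of the $N_0$-orbits is $e^{v_0}$. So for any $N_0$-invariant
convex function $w$ we have
\[
\mathrm{div}_Y(e^{v_0}\nabla w)=e^{v_0}\Delta_Pw\ge0
\]
as measures. The divergence of the $Q$-invariant field $e^{v_0+v_+}\nabla v_+$
is $e^{v_0+v_+}(\Delta_Pv_++|\nabla v_+|^2)$, and it integrates to zero over
$Y/Q$. Thus $v_+$ is constant, and $v_0$ is $Q$-invariant. Now
$e^{v_0}\nabla u$ is $Q$-invariant, and integrating its divergence gives
$\Delta_Pu=0$. A convex harmonic function is affine.
\end{proof}

\begin{lem}\label{lem:geom}
Every composition factor of the $\pi$-module $\n_+$ admits an equivariant
totally geodesic map from $Y$ to its space of inner products.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:stokes} each $v_E$ is affine, so $\tr S'=0$. Hence
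$\langle S'u,u\rangle=0$ for all $u$ in an orthonormal eigenbasis of $S$. If
$z$ is the eigenvalue of $u$, the semidefinite form in \eqref{eq:key} vanishes
on $u$. So $u$ lies in its kernel, which means $S'u=0$. Thus $S'=0$, and $G_E$
sends geodesics to geodesics.

The same argument applies to the restriction of $G_E$ to an $\cH$-invariant
subspace $E_1$. The operator $S_1$ of the restriction is $S$ followed by the
orthogonal projection to $E_1$. For $u\in E_1$ we get
$4|Su|^2=G_E''(u,u)=4|S_1u|^2$, so $S$ preserves $E_1$. Therefore the
orthogonal complement of $E_1$ is the same at all points of $P$, and is
$\cH$-invariant.

So $E$ is a sum of irreducible $\cH$-modules, on each of which $G_E$ sends
geodesics to geodesics. The normal subgroup $N_0$ acts unipotently, so it acts
trivially on them. Hence they are irreducible $Q$-modules, and the maps descend
to $Y$. They are totally geodesic by Remark~\ref{rmk:reg}.
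\end{proof}

To deal with $\n_0$ we use the following fact, which for manifolds is
essentially in~\cite{AP}. We write $d_a$ for the displacement function of an
isometry $a$, and $\Min(A)$ for the set where all $d_a$, $a\in A$, attain their
infima.

\begin{lem}\label{lem:ab}
Let $A$ be an abelian isometry group of a finite-dimensional proper CAT($0$)
space, with $\Min(A)=\emptyset$. Then the normalizer of $A$ fixes a point $\xi$
at infinity whose Busemann function is invariant under the centralizer of $A$.
\end{lem}

\begin{proof}
Consider the finite intersections of the sets $\{d_a\le\inf d_a+\e\}$, for
$a\in A$ and $\e>0$. They are closed and convex. They are nonempty, because the
projection to an $A$-invariant convex set does not increase displacements.
Their intersection is empty, and the intersection of their ideal boundaries is
the fixed point set of $A$ at infinity. By~\cite[Theorem 1.1]{CL} this set is
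nonempty and has intrinsic Tits radius at most $\pi/2$.
By~\cite[Proposition 3.1]{CM1} it has a canonical center $\xi$, which is fixed
by the normalizer.

Suppose that $\gamma$ centralizes $A$ and increases the Busemann function
$b_\xi$. Then $\gamma$ has positive translation length, so its forward orbit
stays within sublinear distance from a ray~\cite{KM}. Each $d_a$ is constant on
the orbit, and hence by convexity bounded on the ray. So $A$ fixes the endpoint
of the ray. But $b_\xi$ grows linearly along the ray, so this endpoint is at
distance more than $\pi/2$ from $\xi$, a contradiction.
\end{proof}

\begin{lem}\label{lem:flat}
There is an isometric splitting $P=\R^m\times Y$ in which $N_0$ is the group of
translations of $\R^m$. Moreover, $Y$ is a weak Hadamard $Q$-manifold.
\end{lem}

\begin{proof}
Write $P=\R^s\times P'$, where $P'$ has no Euclidean factor. Isometries respect
this splitting~\cite[II.6.15]{BH}. Let $A$ be the center of the image of $N_0$
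in $\mathrm{Iso}(P')$. If $\Min(A)$ were empty, Lemma~\ref{lem:ab} would give a
Busemann function on $P'$ whose pullback to $P$ satisfies the assumptions of
Lemma~\ref{lem:stokes}. It would be affine, and $P'$ would split off a line. So
$\Min(A)$ is a nonempty convex set that is invariant under a cocompact group.
By geodesic completeness it equals $P'$. Thus $A$ consists of Clifford
translations of $P'$, and so is trivial.

Hence $N_0$ is a connected nilpotent group of motions of $\R^s$. Such a group
is abelian, and has nonempty set $\Min$. This set is again invariant under a
cocompact group, so $N_0$ consists of translations. This gives the splitting.

The horizontal distribution of $X_\infty\to X_\infty/N$ is now integrable, its
leaves being the $N$-translates of $\R\times\{0\}\times Y$. So the O'Neill
tensor vanishes for $g$. For $g_\tau$ it tends to zero, uniformly on
$\{|b|\le1\}$. Thus on this set the quotient metrics of the $g_\tau$ have
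$-C\le K\le o(1)$ as $\tau\to0$.

Approximate $b$ in $C^2$ near $Y\subset X_\infty/N$ by smooth $Q$-invariant
functions. Write their zero sets as graphs over one of them, using a smooth
invariant transverse flow. We get smooth equivariant embeddings of a fixed
smooth $Q$-manifold, and they converge in $C^2$ to a parametrization of $Y$.
Pull back the quotient metrics of $g_{\tau_i}$, where $\tau_i\to0$. The
pullbacks converge in $C^1$ to the metric of $Y$. The second fundamental forms
tend to zero, because $b$ has zero Hessian. The Gauss equation now gives the
required curvature bounds.
\end{proof}

\section{Ends with abelian normal subgroups}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:end}]
Let $X$ be the universal cover of $V$. The set $\cE=B\times[0,\infty)$ lifts to
a neighborhood of an end of $M=X/\Gamma$. Since $\cE$ has finite volume, the
injectivity radius of $M$ tends to zero along it.

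As $K<0$, an axial isometry has a unique axis. If all nontrivial elements of
$A$ were axial, they would have a common axis, invariant under $\Gamma$. Then
the injectivity radius of $M$ would be bounded away from zero. So $A$ contains
a parabolic element $a$. Let $\xi$ be given by Lemma~\ref{lem:ab}. The geodesic
flow $\phi_t$ towards $\xi$ descends to $M$, and is $1$-Lipschitz for $t\ge0$.

Every forward orbit in $M$ leaves each compact set for good. Otherwise there
are $x\in X$, $t_k\to\infty$ and $\gamma_k\in\Gamma$ with
$\gamma_k\phi_{t_k}x\to y$. The function $d_a(\phi_tx)$ is nonincreasing. So by
discreteness we may assume that $a'=\gamma_ka\gamma_k^{-1}$ is independent of
$k$, and then $d_{a'}$ is constant on the flow line through $y$. Since $K<0$,
this line is an axis of $a'$, which is absurd.

Choose $\e>0$ such that the $\e$-thin part of $M$ misses $B\times\{0\}$, and
choose $\cE'=B\times[s,\infty)$ inside the thin part. The thin part is forward
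invariant, so $\phi_t(\cE')\subset\cE$ for $t\ge0$. Any two forward orbits stay
a bounded distance apart, so each compact subset of $M$ eventually flows into
$\cE$. Thus a sphere in $\cE'$ that is null-homotopic in $M$ is null-homotopic
in $\cE$. Hence $B$ is aspherical, and $\pi_1B=\Gamma$.

The group $\Gamma$ changes $b_\xi$ by a homomorphism $\Gamma\to\R$ that
vanishes on the centralizer of $A$. Under the last assumption of the theorem
this homomorphism is trivial. Then $\{b_\xi=0\}/\Gamma$ is a manifold with the
dimension and the homotopy type of $B$, so it is compact. It flows into $\cE$,
so $\{b_\xi\le-t\}/\Gamma$ is a neighborhood of the end for large $t$.
\end{proof}

\begin{lem}\label{lem:inj}
Let $V$ and $B$ be as in the first sentence of Theorem~\ref{thm:end}. If
$\pi_1B$ has a nontrivial abelian normal subgroup $A$ with torsion-free word
hyperbolic quotient, then $B$ is $\pi_1$-injective.
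\end{lem}

\begin{proof}
Suppose not. By Theorem~\ref{thm:end} the image $\Gamma$ has no nontrivial
abelian normal subgroups, so $\pi_1B\to\Gamma$ factors through $\pi_1B/A$. Let
$\hat\cE\subset X$ be the component of the preimage of
$\cE=B\times[0,\infty)$ whose stabilizer is $\Gamma$. Choose $\e$, less than
the Margulis constant, such that the $\e$-thin part of $V$ misses
$B\times\{0\}$.

Suppose that $z\in\pi_1V$ is nontrivial, and that the convex set $\{d_z<\e\}$
meets $\hat\cE$. Then this set lies in $\hat\cE$. It is invariant under the
centralizer $C(z)$, so $C(z)$ lies in $\Gamma$ and lifts to $\pi_1B$. The lift
injects into $\pi_1B/A$, and hence $C(z)$ is cyclic.

By the Margulis lemma there is $k$ such that $z^k$ and $w^k$ generate a
nilpotent group whenever $z$ and $w$ move some point by less than $\e$. Let
$z,w\ne1$ move $x\in\hat\cE$ by less than $\e/k$. The center of
$\langle z^k,w^k\rangle$ lies in the cyclic group $C(z^k)$, so it contains a
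nontrivial power of $z^k$. Centralizers in torsion-free nilpotent groups are
isolated, so $z^k$ and $w^k$ commute. Thus $C(z^k)=C(w^k)$ depends only on $x$,
and is locally constant in $x$. It is defined on the connected preimage in
$\hat\cE$ of some $B\times[s,\infty)$. So it is a nontrivial cyclic normal
subgroup of $\Gamma$, a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (1) implies (2), and (3) implies (1) by Theorems~\ref{thm:real}
and~\ref{thm:ont}. Assume (2), and take $\Lambda$ and $Y$ from
Section~\ref{sec:lim}. By Lemma~\ref{lem:flat}, $Y$ is a weak Hadamard
$Q$-manifold, and $\n_0$ carries a $\pi$-invariant inner product. So the
composition factors of $\n_0$ are geometric. Those of $\n_+$ are geometric by
Lemma~\ref{lem:geom}. By Lemma~\ref{lem:factors} these are all the monodromy
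factors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
A circle bundle or a principal torus bundle over a closed manifold of $K\le0$
is a Seifert manifold with finite monodromy. So Theorem~\ref{thm:real} applies
to it.

Let $\pi\ne1$ be torsion-free and virtually polycyclic, and let $\Lambda$ be
its Fitting subgroup. Then $Q$ is virtually abelian. So it acts properly and
isometrically on some $Y=\R^s$, with a finite index normal subgroup $Q_1$
acting as a lattice of translations. A monodromy factor $E$ is semisimple over
$Q_1$. Hence $E=\bigoplus E_\chi$, where $\chi$ ranges over linear forms on
$\R^s$, and $e^{-\chi(q)}q$ preserves some inner product $G_\chi$ on $E_\chi$
for all $q\in Q_1$. The maps $y\mapsto\bigoplus e^{-2\chi(y)}G_\chi$ are
totally geodesic and $Q_1$-equivariant. As the $G_\chi$ vary, these maps form a
convex cone on which $Q/Q_1$ acts linearly. Averaging shows that $E$ is
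geometric.

By~\cite{Bau}, an infrasolvmanifold with fundamental group $\pi$ is
diffeomorphic to the quotient of a simply connected nilpotent Lie group by an
affine action of $\pi$. In this action $\Lambda$ acts by translations, and the
orbit space of its Mal'cev completion is a Euclidean space $Y$ as above. So
the manifold is a Seifert manifold for $(\pi,\Lambda,Y)$.

Conversely, if $\pi$ in Theorem~\ref{thm:main}(3) is amenable, then $Q$ is
virtually abelian by~\cite{AB}. So $\pi$ is virtually polycyclic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Take $\Lambda$ and $Y$ from Theorem~\ref{thm:main}. The image of $\Lambda$ in
$Q'$ is finite, so after passing to a finite index subgroup we may assume that
$\Lambda\le\Lambda'$. The group $\Lambda'/\Lambda$ is a nilpotent normal
subgroup of the CAT($0$) group $Q$. By the flat torus
theorem~\cite[II.7]{BH} and geodesic completeness, $Y=\R^k\times Y'$. Here
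$\Lambda'/\Lambda$ is cocompact on $\R^k$, and $Q'$ acts properly and
cocompactly on $Y'$. Moreover, the monodromy factors of $\Lambda'$ that do not
come from $\Lambda$ have finite image.

Let $E$ be the sum of all the monodromy factors of $\Lambda'$. It is the real
form of the sum of the rational composition factors, so it contains an
invariant lattice. We have an equivariant totally geodesic map $Y\to\cS(E)$.
It is $\Lambda'$-invariant, so it is bounded, and hence constant, along $\R^k$.
Thus it induces a map $f\colon Y'\to\cS(E)$.

Since $f$ is Lipschitz, it multiplies the speeds of asymptotic geodesics by the
same factor. The space $Y'$ is Gromov hyperbolic, so any two of its points at
infinity are joined by a geodesic. Hence the factor is the same for all
geodesics. If it is zero, then $\rho(Q')$ is bounded and discrete, and so
finite. Otherwise $f$ is a homothety onto a complete totally geodesic
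submanifold $\Sigma$. This is a symmetric space, it has rank one by
hyperbolicity, and the kernel of $\rho$ is finite by properness.

The stabilizer of $\Sigma$ in $GL(E)$ contains, with finite index, the product
of the semisimple group of transvections of $\Sigma$ and a compact group. So it
has finite index in a real algebraic group. Let $\mathbf H$ be the Zariski
closure of $\rho(Q')$. Then a finite index subgroup of $\mathbf H(\Z)$ that
contains $\rho(Q')$ preserves $\Sigma$, and acts on it properly. As $\rho(Q')$
is cocompact on $\Sigma$, it has finite index in $\mathbf H(\Z)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:obs}]
Suppose that there is such an end. The group $\pi=\pi_1(B\times T^k)$ has a
normal subgroup $\Z^{2+k}$, on which it acts through $SL_2(\Z)$, and the
quotient $Q'$ is a hyperbolic surface group. By Lemma~\ref{lem:inj} the end is
$\pi_1$-injective. Since $SL_2(\Z)$ has finite abelianization, the end is a
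cusp by Theorem~\ref{thm:end}. By Corollary~\ref{cor:hyp} the epimorphism
$Q'\to SL_2(\Z)$ has finite kernel. This is impossible, because $Q'$ is
torsion-free and $SL_2(\Z)$ is not.
\end{proof}

\begin{rmk}
The assertion on circle bundles in Corollary~\ref{cor:ex} has a converse. Let
$M$ be a closed aspherical manifold such that $\pi_1M$ has no nontrivial
abelian normal subgroups. Suppose that a circle bundle over $M$ is a
$\pi_1$-injective cross-section of an end. By Theorem~\ref{thm:end} the end is
a cusp, and the group $\Lambda$ of Theorem~\ref{thm:main} must have finite
index in the fundamental group of the fiber. A finite normal subgroup of $Q$
acts trivially on $Y$, so $Y$ is a weak Hadamard $\pi_1M$-manifold.
\end{rmk}

\end{document}
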